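# The Cohen–Jones–Segal conjecture for general Fano hypersurfaces of index at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^n$ be a general hypersurface of degree $e\le n-2$, or any smooth hypersurface of degree $e\ge3$ with $n\ge 2e(e-1)$. We prove that the space of degree $d$ holomorphic maps from a compact Riemann surface to $X$ has the integral homology of the space of continuous maps, in a range growing linearly with $d$. If $e\le n-3$, the same holds for homotopy groups.

## 1. Introduction

Let $C$ be a compact Riemann surface of genus $g$ and let $X\subset\mathbb P^n$ be a smooth complex variety. Write $\mathrm{Hol}_d(C,X)\subset \mathrm{Map}_d(C,X)$ for the spaces of holomorphic and continuous maps of degree $d$. For $C=\mathbb P^1$, write $\mathrm{Hol}^*_d(\mathbb P^1,X)\subset\Omega^2_dX$ for the based versions.

Segal [Se] proved that for $X=\mathbb P^n$ these inclusions are homology equivalences in a range growing with $d$. The Cohen–Jones–Segal conjecture predicts that the based inclusion behaves in the same way for Fano varieties. See [CJS], and [DLTT, Ta] for the current formulation.

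**Previous results.** Theorems of this type are known for:

- Grassmannians and flag manifolds [Ki, BHMM];
- toric varieties [Gu] and certain other almost homogeneous varieties [BHM];
- certain blow-ups of projective space, including the quintic del Pezzo surface [DT];
- quartic del Pezzo surfaces [DLTT].

Much less is known for hypersurfaces of degree $e\ge3$. Riedl and Yang [RY] proved that spaces of rational curves on a general hypersurface with $e\le n-2$ are irreducible, which determines $H_0$. For affine hypersurfaces in more than $2^e(e-1)$ variables, Browning and Sawin [BS] computed the first page of a spectral sequence for the stable cohomology, and conjectured a comparison with the double loop space. The circle method also gives motivic asymptotics in exponentially many variables [Bu], and point counts in quadratically many variables [HL]. To my knowledge, the conjecture was not known for any hypersurface of degree at least three and dimension at least three.

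**The result.** Let $X\subset\mathbb P^n$ be a smooth complete intersection, defined by forms $F=(F_1,\dots,F_c)$ of degrees $e_i\ge2$, with $c\ge1$. Put
$$\nu=\dim X,\qquad \iota=n+1-\sum e_i,\qquad \delta=\sum(e_i-1).$$
Thus $-K_X=\iota H$, where $H$ is the hyperplane class, and $\iota\le\nu$. For a positive-dimensional subvariety $Y\subset X$, let $a(Y)$ be the least $t$ such that $K_{\tilde Y}+tH$ is pseudo-effective on a resolution $\tilde Y$.

**Theorem.** *Suppose that $X$ is one of the following:*

1. *a general hypersurface of degree $e\le n-2$;*
2. *any smooth hypersurface of degree $e\ge3$ with $n\ge 2e(e-1)$;*
3. *any smooth complete intersection with $\iota\ge3$ such that $a(Y)<\iota$ for all $Y\subsetneq X$.*

*For every $C$ there are constants $\epsilon_0>0$ and $b$ such that*
$$H_i(\mathrm{Hol}_d(C,X);\mathbb Z)\longrightarrow H_i(\mathrm{Map}_d(C,X);\mathbb Z)$$
*is an isomorphism for $i\le\epsilon_0d-b$. If $\iota\ge4$, the same holds for homotopy groups. Both statements also hold for $\mathrm{Hol}^*_d(\mathbb P^1,X)\to\Omega^2_dX$, for every base point.*

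Case 1 is contained in case 3 by a theorem of Jovinelly, Lehmann and Riedl [JLR, Theorem 1.9]. We do not treat index one or two.

Let $\hat X$ be the affine cone over $X$ and put $\Sigma=\hat X\setminus0$. By Hamm [Ha], $\Sigma$ is $(\nu-1)$-connected. Since $\Omega^2_dX\simeq\Omega^2\Sigma$, the theorem shows that for large $d$ the reduced homology of $\mathrm{Hol}^*_d$ vanishes below degree $\nu-2$ and equals $H_\nu(\Sigma)$ in that degree. For a general cubic fourfold, for example, $H_1=0$ and $H_2$ has rank $22$.

**Method.** We use the idea that Farb and Wolfson [FW], following Segal, apply to $\mathbb P^n$. One embeds the space of maps in the contractible space of all tuples of polynomials, filters by the common factor, recognizes the deeper pieces as the same spaces in lower degree, and inducts.

Here the tuples satisfy $F(f)=0$. They still form a cone, but the cone and its filtration are singular. We control the singularities using perverse sheaves and Drinfeld's local models. Extracting a large common factor then gives the central induction, Proposition 5. It determines the homology of the tuples that do not vanish on a given finite set. An inclusion–exclusion argument passes from finite sets to all of $C$.

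Implied constants depend only on $X$ and $C$.

## 2. Dimension estimates and common factors

Call $u:C\to X$ *$m$-free* if $H^1(u^*T_X(-D))=0$ for every effective divisor $D$ of degree $m$. Apart from $\iota\ge3$, the hypotheses of the theorem are used only in the next proposition.

**Proposition 1.** *There is $\eta>0$ such that, for all $d,m\ge0$, the maps in $\mathrm{Hol}_d(C,X)$ that are not $m$-free form a set of dimension at most $(\iota-\eta)d+O(m+1)$.*

Estimates of this kind are due to Lehmann, Riedl and Tanimoto [LRT], whose approach we follow in case 3. Case 2 is a singular-locus estimate in the style of the function field circle method; compare [HL].

*Proof in case 3.* In bounded dimension, the pseudo-effective thresholds $\ge1$ of big and nef Cartier divisors on smooth varieties form a finite set [HaLi]. So we may fix a rational number $a\in(1,\iota)$ exceeding $a(Y)$ for all $Y\subsetneq X$.

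Let $R$ be a component of the locus in question. Fix a reduced divisor $D'$ of degree $m+2g$, and let $R'$ be a component of a nonempty fibre of the evaluation map $R\to X^{D'}$. Then $\dim R\le\dim R'+O(m+1)$.

For $u\in R'$, the bundle $u^*T_X(-D')$ is not generically generated by its sections. Otherwise, for every $D$ of degree $m$ there would be a map $\mathcal O(D'-D)^\nu\to u^*T_X(-D)$ with torsion cokernel, and $u$ would be $m$-free. By generic smoothness, $C\times R'\to C\times X$ is therefore not dominant.

Let $\mathcal Y\to C$ be a resolution of the closure of its image. General members of $R'$ lift to sections $s$ that sweep out $\mathcal Y$. The normal bundle of a general $s$ is generically generated by sections, so its $h^0$ is at most its degree plus its rank. Hence
$$\dim R'\le -K_{\mathcal Y/C}\cdot s+\nu .$$
A general fibre of $\mathcal Y\to C$ is a point or a resolution of a proper subvariety of $X$, so $K_{\mathcal Y/C}+aH$ is big on it. Represent $aH$ by a general klt boundary. Weak positivity of direct images of relative log pluricanonical sheaves [Ca, Theorem 4.13] shows that $K_{\mathcal Y/C}+aH$ is pseudo-effective. Thus $-K_{\mathcal Y/C}\cdot s\le ad$, and we take $\eta=\iota-a$.

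*Proof in case 2.* We may assume $d-m\ge2g$, since otherwise the trivial bound $O(d+1)$ suffices. Suppose $u$ is given by $f\in H^0(L)^{n+1}$ and $H^1(u^*T_X(-D))\ne0$. The kernel of $dF_f:L^{\oplus(n+1)}\to L^e$ surjects onto $u^*T_X$. So there is a nonzero functional $\alpha$ on $H^0(L^e(-D))$ that kills $\partial_iF(f)\cdot H^0(L(-D))$ for all $i$.

Let $I$ and $U$ be the left and right kernels of the pairing
$$H^0(L^{e-1})\times H^0(L(-D))\to\mathbb C$$
defined by $\alpha$. We claim that $\dim U\le2g$. If not, let $G$ be the base divisor of $U$. Then $L(-D-G)$ has degree at least $2g$, and it is generated by two elements of $U$. Their Koszul complex and the vanishing $H^1(L^{e-2}(D+G))=0$ show that $\alpha$ kills $H^0(L^e(-D-G))$. But $H^0(L(-D))$ surjects onto $L(-D)|_G$, and the $\partial_iF(f)$ have no common zero. Hence $\alpha=0$, a contradiction.

It follows that $\dim I\le(e-2)d+m+2g$. At a general point $p$, no nonzero element of $I$ vanishes to order $\dim I$. Put $j=\lceil\dim I/(e-1)\rceil$. Since $X$ is smooth, the cone
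$$\{f':\partial_iF(f')\in I\text{ for all }i\}$$
meets the linear space $\{\mathrm{ord}_pf'\ge j\}$ only at $0$. So this cone, which contains $f$, has dimension at most $(n+1)j$.

The triples $(L,D,\alpha)$ depend on $ed+O(1)$ parameters. This gives the estimate with $\eta=(n+1)/(e-1)-2e>0$. ∎

### Spaces of tuples

Let $J$ be $\mathrm{Pic}^d(C)$ or its universal cover; the latter is needed only for homotopy groups. Fix a Poincaré bundle that is trivial along one point of $C$. For $d\ge2g$, let $V_d\to J$ be the vector bundle with fibres $H^0(L)^{n+1}$, and put
$$Z_d=\{(L,f)\in V_d:F(f)=0\},\qquad M_d=\{(L,f)\in Z_d: f\text{ has no zero}\}.$$
For $J=\mathrm{Pic}^d(C)$ we have $M_d/\mathbb C^*=\mathrm{Hol}_d(C,X)$. The dimension of $V_d$ minus the number of equations of $Z_d$ is
$$v_d=\iota d+\nu(1-g)+1 .$$

A nonzero $f$ has a common factor, which is a divisor $E$ of some degree $j$. Dividing by it gives a map $u\in\mathrm{Hol}_{d-j}(C,X)$. The $0$-free maps form a manifold of the expected dimension, so Proposition 1 gives
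$$\dim\{f\in Z_d:\deg E=j\}\le v_d-(\iota-1)j+O(1).\tag{1}$$
The term $O(1)$ is absent on the locus where $u$ is $0$-free.

Let $B_d\subset Z_d$ be the closure of the set where $f=0$ or $u$ is not $(3\delta j+1)$-free. Points outside $B_d$ are called *good*.

**Lemma 2.** *There is $\epsilon\in(0,1]$ with $\dim B_d\le v_d-\epsilon d+O(1)$. For large $d$, the space $Z_d$ is a local complete intersection of dimension $v_d$, and $Z_d\setminus M_d$ has codimension at least $\iota-1$.*

*Proof.* The excluded points with $\deg E=j$ satisfy (1). By Proposition 1 they also have dimension at most $(\iota-\eta)d+O(j+1)$. For a small constant $\theta>0$, use the first bound when $j\ge\theta d$ and the second when $j<\theta d$. This bounds $\dim B_d$. The other assertions follow from the form of (1) without error term at good points. ∎

For a finite set $S\subset C$, let $Z_d^S\subset Z_d$ be the open set where $f$ has no zero in $S$.

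When $C=\mathbb P^1$, we regard $f$ as a polynomial in $t$ of degree at most $d$, and write $f(\infty)$ for its coefficient of $t^d$. For $\sigma\in\Sigma$, let $Z_{d,\sigma}$ be the fibre over $\sigma$ of the evaluation $Z_d^{\{\infty\}}\to\Sigma$. As $s\to0$, the action
$$f(t)\mapsto s^df(t/s)\tag{2}$$
contracts $Z_{d,\sigma}$ to the point $\sigma t^d$.

## 3. Depth

Fix a coefficient field $k$. A constructible complex $\mathcal F$ on a complex analytic space $Y$ has *depth $\ge v$* if it lies in ${}^pD^{\ge v}$ for the middle perversity. We use the following standard facts [BBD; KS, Chapters III, VIII, X].

- **(D1)** The constant sheaf on a manifold has depth equal to its dimension. Restriction to the common zero set of $r$ functions lowers depth by at most $r$. In particular $k_{Z_d}$ has depth $\ge v_d$.
- **(D2)** If $j$ is the inclusion of the complement of an analytic subset, $Rj_*j^*$ does not lower depth. Taking cones or vanishing cycles lowers it by at most one.
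- **(D3)** If $\mathcal F$ has depth $\ge v$ and $B\subset Y$ is closed analytic, then $H^i_B(Y,\mathcal F)=0$ for $i<v-\dim B$.
- **(D4)** Let $\mathbb R_{>0}$ act with positive weights on the fibres of a vector bundle. Suppose $Y$ is closed and invariant, and $\mathcal F$ is locally constant along orbits. Then restriction to the part of $Y$ in the zero section does not change $R\Gamma(Y,\mathcal F)$.

Two consequences will be used repeatedly.

**Comparison.** Suppose a morphism between complexes of depth $\ge v$ is an isomorphism outside an analytic set of dimension $s$. Then it is an isomorphism on stalk cohomology and on hypercohomology in degrees $<v-s-1$. This is (D3) applied to its cone.

**Specialization.** Let $Y\to T$ be a map to a manifold and let $\mathcal F$ have depth $\ge\dim T+v$. Suppose that along the fibre $Y_{t_0}$, outside an analytic set of dimension $s$, the pair $(Y,\mathcal F)$ is locally a product over $T$. Pull back along a holomorphic disc centred at $t_0$, and let $\psi$ denote nearby cycles. Then
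$$\mathcal F_y\to(\psi\mathcal F)_y$$
is an isomorphism in degrees $<v-s$, for all $y\in Y_{t_0}$. Indeed, the pullback has depth $\ge v+1$ by (D1). Its vanishing cycles have depth $\ge v$ and support of dimension at most $s$.

### The comparison complex

Let $h:Y\to\hat X^S$ be a continuous map such that $Y^\circ=h^{-1}(\Sigma^S)$ has analytic complement, and let $j:Y^\circ\to Y$ be the inclusion. Pullback by $h$ defines
$$K_Y=\mathrm{Cone}\big(R\Gamma(\Sigma^S,k)\otimes k_Y\to Rj_*k_{Y^\circ}\big).$$
This complex lies in degrees $\ge-1$. It has depth $\ge v-1$ if $k_Y$ has depth $\ge v$. Multiplying $h$ by nowhere vanishing functions does not change it locally. For $Y'\subset Y$ there is a map $K_Y|_{Y'}\to K_{Y'}$, which is an isomorphism wherever $Rj_*k$ commutes with restriction.

## 4. Local models

The construction in this section is a small variant of Drinfeld's proof [Dr] of the Grinberg–Kazhdan theorem.

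An *arc of order $\rho$* is a holomorphic germ $f=t^\rho\gamma(t)$, where $\gamma$ takes values in $\Sigma$. Choose linear coordinates $(x_0,x,y)\in\mathbb C\times\mathbb C^\nu\times\mathbb C^c$ such that $x_0$ and $\det A$ are nonzero at $\gamma(0)$, where $A=\partial F/\partial y$. Note that $\det A$ is homogeneous of degree $\delta$. After multiplying by a unit, we assume $x_0(f)=t^\rho$.

Consider tuples of polynomials $(q,Q,x,y)$, where $q$ and $Q$ are monic of degrees $\rho$ and $\delta\rho$, and where $\deg x\le3\delta\rho$ and $\deg y\le2\delta\rho$. Let $N$ be the scheme of such tuples satisfying
$$Q\mid\det A(q,x,y),\qquad tQ^3\mid(\mathrm{adj}A\cdot F)(q,x,y),$$
with $\det A/Q$ prime to $tQ$. These conditions imply $tQ^2\mid F(q,x,y)$. So evaluation at $t=0$ maps $N$ to $\hat X$, and $K_N$ is defined.

A holomorphic or infinitesimal deformation $f'$ of $f$ gives a map from its base to $N$, as follows. Multiply $f'$ by the unique unit that turns its first coordinate into a Weierstrass polynomial $q$, so that $f'=(q,x',y')$. Let $Q$ be the Weierstrass polynomial of $\det A(f')$. Let $x$ and $y$ be the remainders of $x'$ modulo $tQ^3$ and of $y'$ modulo $tQ^2$. Taylor's formula shows that the equations of $N$ hold.

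Conversely, suppose we are given a deformation of the point of $N$ defined by $f$, and a deformation $x'$ of $x(f)$ with $x'\equiv x \pmod{tQ^3}$. Put $y'=y+tQ^2w$. Then
$$\mathrm{adj}A(q,x',y)\cdot F(q,x',y')=tQ^3\Big(r+\frac{\det A}{Q}\,w+tQ\,R(w)\Big),$$
where $r$ is independent of $w$ and $R$ is a polynomial in $w$. By Hensel's lemma, or the implicit function theorem, there is a unique $w$ with $F(q,x',y')=0$. Thus:

> (∗) Deformations of $f$ modulo units correspond bijectively to deformations of its point in $N$, together with arbitrary deformations of the quotient of $x'$ by $tQ^3$.

The value $f'(0)$ is determined up to a scalar by the point of $N$. The conditions "$\mathrm{ord}_0f'\ge r$" and "$f'$ has no zero near $0$" are also pulled back from $N$, since they are the same conditions on the tuple $(q,Q,x,y)$.

Write $K(f)$ for the stalk of $K_N$ at the point defined by $f$. All statements about $K(f)$ below hold for every admissible choice of coordinates.

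**Lemma 3.** *Let $(L,f)\in Z_d$ be good, with common factor $E$. Let $\Pi$ be a nonempty set consisting of $\mathrm{supp}\,E$ and at most one more point. Let $N_p$ be the model of the arc of $f$ at $p$. Then the map of germs*
$$Z_d\to\prod_{p\in\Pi}N_p$$
*is smooth. Hence it is locally the projection from a product with a polydisc.*

*Proof.* We check the lifting criterion for a small extension of Artin local rings with kernel $I$. Suppose we are given a deformation of $(L,f)$, and lifts of its images in the $N_p$.

On the affine curve $C\setminus\Pi$, the corresponding map to the smooth variety $X$ lifts. At $p\in\Pi$, statement (∗) provides a lift of the formal arc with the prescribed image in $N_p$. We are free to change $x'$ by $I\otimes t^{3\delta\rho+1}\mathbb C[[t]]^\nu$, where $\rho=\mathrm{ord}_pf$. In the local coordinates $x/x_0$ on $X$, these changes are exactly the vector fields along $u$ that vanish to order $(3\delta-1)\rho+1$.

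The obstruction to making the lifts agree on the punctured formal discs therefore lies in
$$I\otimes H^1\big(C,u^*T_X(-(3\delta-1)E-\Pi)\big).$$
This group vanishes because the point is good. Once the lifts agree, they glue to a line bundle with a tuple of sections. ∎

For an arc of order zero, $N$ is a chart of $X$. Scalars act trivially on all the models. So for $C=\mathbb P^1$, taking $\infty\in\Pi$ shows that
$$Z_d^{\{\infty\}}\to\Sigma\times\prod_{p\in\mathrm{supp}E}N_p\quad\text{is smooth at good points.}\tag{3}$$
By Lemma 2, for large $d$ every $Z_{d,\sigma}$ is then a complete intersection of dimension $\iota d$, in which the complement of $M_d$ has codimension at least $\iota-1$.

## 5. Arcs of high order

In this section $C=\mathbb P^1$, and $K$ denotes the comparison complex for evaluation at $t=0$. We first use the spaces $Z_{\rho,\sigma}$ as transversal slices, in the way Zastava spaces are used in [FM].

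**Lemma 4.** *The following hold in cohomological degrees $\le\epsilon\rho-O(1)$.*

*(a) The cohomology sheaves of $K$ are locally constant on $\Sigma t^\rho\subset Z_\rho$.*

*(b) For every arc $f=t^\rho\gamma(t)$ of order $\rho$, the complex $K(f)$ has the same cohomology as the stalk of $K$ at $\gamma(0)t^\rho\in Z_\rho$.*

*Proof.* We may assume $\rho$ is large.

(a) The complex $K$ has depth $\ge\dim\Sigma+\iota\rho-1$. By (3) it is locally a product over $\Sigma$ at good points. So Specialization applies, in the stated range, to any disc $\lambda\mapsto\sigma_\lambda$ in $\Sigma$.

The nearby stalk at $\sigma_0t^\rho$ is the cohomology of $K$ on a ball about $\sigma_\lambda t^\rho$ in $Z_{\rho,\sigma_\lambda}$. By the contraction (2), this is the stalk at $\sigma_\lambda t^\rho$. Thus all generization maps along discs are isomorphisms. By curve selection, a constructible sheaf with this property is locally constant.

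(b) Put $\sigma=\gamma(0)$, and let $o_\lambda\in N$ be the point defined by the arc $t^\rho\gamma(\lambda t)$. Let $\tau:N\to T$ send $(q,Q,x,y)$ to the quotient of $x$ by $t^\rho$, where $T$ is the affine space of possible quotients.

Near $o_0$, taking $x'=x$ in (∗) gives a universal family of arcs $f'=(q,x,y')$, defined on a fixed small disc. Let $\mathbf a=(a_0,\dots,a_{\rho-1})\in\mathbb C^{(n+1)\rho}$ be the first $\rho$ Taylor coefficients of $f'$.

We claim that $(\tau,\mathbf a)$ embeds the germ $(N,o_0)$ in $T\times\mathbb C^{(n+1)\rho}$ with $\rho\sum e_i$ equations, and that the fibre of $\tau$ is the germ $(Z_{\rho,\sigma},\sigma t^\rho)$. It suffices to check this over Artin rings.

Given $(\tau,\mathbf a)$, the only remaining unknown is the quotient $y''$ of $y'$ by $t^\rho$. Require the coefficients of $F_i(f')$ in degrees $\ge e_i\rho$ to vanish. The linearization of these equations in $y''$ is the invertible matrix $A(\sigma)$, so they determine $y''$ uniquely. The lower coefficients give the $\rho\sum e_i$ equations. If $\tau=\tau(o_0)$, the solution is the constant $y''=y(\sigma)$, and the remaining equations are those of $Z_{\rho,\sigma}$. This proves the claim.

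The fibre has dimension $\iota\rho$. Hence, near $o_0$, the space $N$ is flat over $T$ and $K_N$ has depth $\ge\dim T+\iota\rho-1$.

At a good point of this fibre near $o_0$, all zeros of $f'$ lie in the small disc. The universal family then defines a map of germs $N\to T\times\prod_pN_p$, with $p$ running over these zeros. This map is smooth on the fibre by (3). By the fibrewise flatness criterion it is smooth. So $(N,K_N)$ is locally a product over $T$ at these points.

Both $K_N$ and $K$, restricted to $Z_{\rho,\sigma}$, map to $K_{Z_{\rho,\sigma}}$, and both maps are isomorphisms at good points. By Comparison, $(K_N)_{o_0}$ and $K_{\sigma t^\rho}$ agree in the stated range.

It remains to compare $(K_N)_{o_0}$ with $K(f)=(K_N)_{o_1}$. Apply Specialization to the disc $\lambda\mapsto\tau(o_\lambda)$. The nearby stalk at $o_0$ is the cohomology of $K_N$ on
$$U(r,\lambda)=\{\tau=\tau(o_\lambda),\ |a_i|<r^{\rho-i}\text{ for all }i\},\qquad 0<\lambda\ll r\ll1 .$$
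The substitution $f'(t)\mapsto s^{-\rho}f'(st)$, for $s>0$, induces an action on $N$ that preserves $K_N$ and sends $o_\lambda$ to $o_{s\lambda}$. Fix a small $\lambda_0>0$. The action identifies $U(r,\lambda)$ with $U(r\lambda/\lambda_0,\lambda_0)$. As $\lambda\to0$, the latter sets form a neighbourhood basis of $o_{\lambda_0}$ in its fibre. So the nearby stalk is $(K_N)_{o_{\lambda_0}}\cong(K_N)_{o_1}$. ∎

**Proposition 5.** *For every $\ell$ there is $\rho(\ell)\ge1$ such that $K(f)$ lies in degrees $\ge\ell$ for all arcs $f$ of order at least $\rho(\ell)$.*

*Proof.* We use induction on $\ell$. The case $\ell=-1$ is trivial. Assume the statement for $\ell$, put $\rho=\rho(\ell)$, and let $d$ be large. Consider the tuples with common factor $t^\rho$:
$$Y=\{f\in Z_d:t^\rho\mid f\},\qquad Y_\infty=\{f\in Y:f(\infty)=0\}.$$

*Step 1: $R\Gamma(Y,K)=0$.* The cone $Z_d$ is contractible. Evaluation $Z_d^{\{0\}}\to\Sigma$ is a homotopy equivalence, by the homotopy $f(st)$. Hence $R\Gamma(Z_d,K)=0$. By (D4), both $R\Gamma(Z_d,K)$ and $R\Gamma(Y,K)$ equal the stalk of $K$ at the origin.

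*Step 2: $H^{\ell+1}_{Y_\infty}(Y,K)=0$.* The complex $K|_Y$ has depth $\ge v_d-1-(n+1)\rho$. By (D3) and Lemma 2, we may delete $B_d$ once $d$ is large.

At a good point of $Y_\infty$, Lemma 3 writes $Z_d$ locally as $N_0\times N'$, where $N_0$ is the model at $t=0$. Both $Y$ and $K$ are pulled back from $N_0$, and $K|_Y$ lies in degrees $\ge\ell$ by induction. The locus $\{f(\infty)=0\}=Z_{d-1}$ is pulled back from $N'$. It has codimension $\iota$ in $Z_d$, so by (D3) the local cohomology of $k$ along it lies in degrees $\ge\iota$. By the Künneth formula, the local cohomology of $K|_Y$ along $Y_\infty$ lies in degrees $\ge\ell+\iota$. This proves Step 2.

*Step 3.* Steps 1 and 2 give $H^\ell(Y\setminus Y_\infty,K)=0$. The action (2) contracts $Y\setminus Y_\infty$ onto $\Sigma t^d$, so $H^\ell(\Sigma t^d,K)=0$.

By Lemma 4(b) and induction, $K$ lies in degrees $\ge\ell$ on $\Sigma t^d$. Hence $\mathcal H^\ell(K)$ has no nonzero section there. It is locally constant by Lemma 4(a), and $\Sigma$ is simply connected, so it vanishes. By Lemma 4(b), $H^\ell(K(f))=0$ for every arc of order $d$. This holds for all large $d$, which completes the induction. ∎

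## 6. Nonvanishing on a finite set

The Poincaré bundle is topologically trivial on each $\{s\}\times J$. Choosing trivializations gives an evaluation map $Z_d^S\to J\times\Sigma^S$.

**Proposition 6.** *The map $Z_d^S\to J\times\Sigma^S$ is an isomorphism on cohomology with coefficients in $k$ in degrees $\le\epsilon d-O(1)$, uniformly in $S$ and $k$.*

*Proof.* First fix $S$ and $\ell$, and let $d\to\infty$. Let $K$ be the comparison complex on $Z_d$ for evaluation on $S$. Since $Z_d$ contracts onto $J$, the complex $R\Gamma(Z_d,K)$ is the cone of the map in question. By (D4) it equals $R\Gamma(Y,K)$, where
$$Y=\{f\in Z_d:\mathrm{ord}_sf\ge\rho(\ell)\text{ for all }s\in S\}.$$

At a good point of $Y$, Lemma 3 shows that the map defining the stalk of $K$ is the tensor product of the corresponding maps for the arcs at the points of $S$. By Proposition 5, each factor is bijective on cohomology below degree $\ell$ and injective in degree $\ell$. The same then holds for the product. So $K$ lies in degrees $\ge\ell$ on $Y\setminus B_d$.

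Also, $K|_Y$ has depth $\ge v_d-1-(n+1)\rho(\ell)|S|$. By (D3) and Lemma 2, $R\Gamma(Y,K)$ lies in degrees $\ge\ell$ for large $d$. Since $\ell$ is arbitrary, the assertion holds in each fixed degree once $d$ is large enough in terms of $S$.

To obtain a uniform range, choose $p\notin S$. Inserting a common zero at $p$ identifies $Z_d$ with $\{f(p)=0\}\subset Z_{d+1}$, compatibly with the evaluation maps. Call this embedding $i$. By (D4), the restriction $H^*(Z_{d+1}^S)\to H^*(Z_d^S)$ is induced by
$$i^*Rj_*k_{Z_{d+1}^S}\to Rj_*k_{Z_d^S}.$$
Both complexes have depth $\ge v_{d+1}-n-1$. The map is an isomorphism at good points of $Z_{d+1}$, because the conditions at $p$ and on $S$ involve different factors in Lemma 3.

By Comparison, the restriction is an isomorphism in degrees $\le\epsilon d-O(1)$, with constants independent of $S$ and $k$. Iterating reduces the proposition to the first part of the proof. ∎

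## 7. From finite sets to the whole curve

Let $\Gamma\to J$ be the bundle whose fibre over $L$ is the space of continuous sections of $L^{\oplus(n+1)}$ with values in $\Sigma$. It contains $M_d$.

**Proposition 7.** *$H_i(\Gamma,M_d;k)=0$ for $i\le\epsilon d/4-O(1)$.*

The proof is a sheaf-theoretic form of Vassiliev's resolution of discriminants [Va].

We use the following fact. Suppose the nonzero stalks of a sheaf of $k$-vector spaces on a locally compact separable metric space lie in a set of covering dimension $\le s$. Then its $H^i_c$ vanishes for $i>s$. Indeed, the sheaf is a filtered union of subsheaves generated by finitely many local sections. Each of these is an iterated extension of sheaves $k_A$, with $A$ locally closed and contained in the given set.

*Proof.* Assume $d$ is large and put $m=\lfloor\epsilon d/4\rfloor$.

*Step 1: a finite-dimensional model for $\Gamma$.* We use Bott's proof of the Lefschetz theorem [Bo]. The function
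$$\phi=\sum|F_i(z)|^2/|z|^{2e_i}$$
on $\mathbb P^n$ has $X$ as a nondegenerate minimum. Away from $X$, the Levi form of $\log\phi$ is a negative definite form plus a form of rank at most $c-1$. So all other critical points have index at least $n-c+1\ge4$. Perturb $\phi$ slightly to make them nondegenerate.

The points that flow down to $X$ form an open set homotopy equivalent to $X$. Let $\Sigma'\subset\mathbb C^{n+1}\setminus0$ be its preimage. Then $\Sigma\to\Sigma'$ is a homotopy equivalence, and $\mathbb C^{n+1}\setminus\Sigma'$ is a finite union of submanifolds of real codimension at least $4$. Replacing $\Sigma$ by $\Sigma'$ in the definition of $\Gamma$ gives a weakly equivalent space $\Gamma'$, which is open in a Banach bundle over $J$.

Choose a sequence of smooth sections of the $(n+1)$-fold sum of the Poincaré bundle whose span is dense in every fibre of this Banach bundle. Using the first $r$ of them, each point $w$ of $W=V_d\times\mathbb C^r$ defines a smooth section over $C$. Put
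$$E(w)=\{z\in C:w(z)\notin\Sigma'\},\qquad W^\circ=\{w:E(w)=\emptyset\},$$
$$W^S=\{w:E(w)\cap S=\emptyset\}.$$
Then $Z_d\cap W^\circ=M_d$ and $Z_d\cap W^S=Z_d^S$. Uniform approximation with partitions of unity shows that $\mathrm{colim}_rW^\circ\to\Gamma'$ is a weak equivalence. So it suffices to prove the vanishing for $(W^\circ,M_d)$, uniformly in $r$.

Sections in $V_d$ take arbitrary values at any $2m+1$ distinct points. This has two consequences. First, for $j\le2m+1$, the set $\{|E(w)|\ge j\}$ is a smooth image of finitely many manifolds of real dimension at most $\dim_{\mathbb R}W+2j-4j$. Hence its covering dimension satisfies
$$\dim\{w:|E(w)|\ge j\}\le\dim_{\mathbb R}W-2j.\tag{4}$$
Second, $W^S\to J\times\Sigma'^S$ is an affine bundle for $|S|\le m$. By Proposition 6,
$$H_i(W^S,Z_d^S;k)=0\qquad\text{for } i\le\epsilon d-O(1),\ |S|\le m.\tag{5}$$

*Step 2: a parameter space for finite sets.* Let $P$ be the set of functions $\mu:C\to[0,1]$ that are nonzero at no more than $m$ points. Give it the Hausdorff metric on the subgraphs $\{(z,s):0\le s\le\mu(z)\}$.

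The space $P$ is a continuous image of $(C\times[0,1])^m$, so it is compact. It is contractible by scaling. The functions with exactly $j$ support points form a $(0,1]^j$-bundle over the configuration space of $j$ points. Thus $\dim P\le3m$.

Put $S_\mu=\mu^{-1}(1)$. The set
$$\mathcal U=\{(\mu,w)\in P\times W:S_\mu\cap E(w)=\emptyset\}$$
is open. Let $G=R(\mathrm{pr}_W)_!k_{\mathcal U}$, so that $G_w=R\Gamma_c(\mathcal U_w,k)$. We claim:

- $G=k$ on $W^\circ$;
- $G_w=0$ if $1\le|E(w)|\le m$;
- $G_w$ lies in degrees $\le m$ if $E(w)$ is finite, and in degrees $\le3m$ always.

The first assertion and the bound $3m$ follow from the properties of $P$. For the others, consider the $\mu\in\mathcal U_w$ with a fixed support not contained in $E(w)$. They form a product of intervals with at least one factor $(0,1]$, which has no compactly supported cohomology. Stratifying by the size of the support, we may therefore discard all such $\mu$.

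For finite $E(w)$, what remains is the set of vectors in $[0,1)^{E(w)}$ with at most $m$ nonzero entries. This set has dimension at most $m$. If $1\le|E(w)|\le m$, it is a product of half-open intervals. The claim follows.

*Step 3: the complement of $W^\circ$.* Let $\omega_Y$ be the dualizing complex, so that $H_c^{-i}(O,\omega_Y)=H_i(O;k)$ for open $O\subset Y$. We show that for $Y=W$ and for $Y=Z_d$,
$$R\Gamma_c(Y\setminus W^\circ,\ \omega_Y\otimes G)\quad\text{lies in degrees}\le-m+O(1).\tag{6}$$
In both cases we apply the dimension fact above to the hypercohomology spectral sequence.

For $Y=W$ we have $\omega_W=k[\dim_{\mathbb R}W]$. Outside $W^\circ$, the stalks of $G$ vanish unless $|E(w)|>m$. Their cohomology above degree $m$ vanishes unless $E(w)$ is infinite. By (4), the degrees that occur are at most
$$\max\{m-2(m+1),\ 3m-2(2m+1)\}=-m-2 .$$

For $Y=Z_d$, the dual of (D1) says that $\mathcal H^a(\omega_{Z_d})$ has support of complex dimension at most $-v_d-a$. By (1) and $\iota\ge3$, the nonzero $f$ with more than $m$ zeros form a set of complex dimension at most $v_d-2m+O(1)$. The real dimension of the intersection of these two sets is at most the sum of the two bounds, namely $-a-2m+O(1)$. On it, $G$ lies in degrees $\le m$. So these points contribute in degrees $\le-m+O(1)$.

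In the same way, the locus $f=0$ contributes in degrees at most $-v_d+g+3m\le -m+O(1)$. This proves (6).

*Step 4: conclusion.* Let $\mathcal C$ be the cone of the natural map $\omega_{Z_d}\to\omega_W$, viewed on $W$. For open $O\subset W$ we have
$$H_c^{-i}(O,\mathcal C)=H_i(O,O\cap Z_d;k).$$
By the projection formula, $R\Gamma_c(W,\mathcal C\otimes G)=R\Gamma_c(\mathcal U,\mathrm{pr}_W^*\mathcal C)$. Compute this by pushing forward to $P$. By proper base change, the stalk at $\mu$ is $R\Gamma_c(W^{S_\mu},\mathcal C)$, which lies in degrees $\le-\epsilon d+O(1)$ by (5).

Since $\dim P\le3m$, the complex $R\Gamma_c(W,\mathcal C\otimes G)$ lies in degrees $\le-m+O(1)$. By (6), and because $G=k$ on $W^\circ$, the same holds for $R\Gamma_c(W^\circ,\mathcal C)$. That is, $H_i(W^\circ,M_d;k)=0$ for $i\le m-O(1)$. ∎

## 8. Proof of the theorem

Take $\epsilon_0=\epsilon/4$. Below, "in the range" means in degrees $\le\epsilon_0d-O(1)$.

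**Homology.** Take $J=\mathrm{Pic}^d(C)$. Proposition 7 holds uniformly for $\mathbb Q$ and all $\mathbb F_p$, so $H_*(\Gamma,M_d;\mathbb Z)$ vanishes in the range. By the relative Gysin sequence, the same holds for the pair $(\Gamma/\mathbb C^*,\mathrm{Hol}_d(C,X))$.

The map $\Gamma/\mathbb C^*\to\mathrm{Map}_d(C,X)$ is a fibration. Its fibre over $u$ consists of a point $L\in\mathrm{Pic}^d(C)$ and a topological isomorphism $u^*\mathcal O(1)\cong L$, up to a constant. This fibre is a principal bundle over $\mathrm{Pic}^d(C)$ with group
$$\mathrm{Map}(C,\mathbb C^*)/\mathbb C^*\simeq H^1(C;\mathbb Z).$$
Its monodromy is the standard isomorphism $\pi_1\mathrm{Pic}^d(C)\cong H^1(C;\mathbb Z)$ given by the Poincaré bundle. So the fibre is weakly contractible. This proves the homology statement.

**Homotopy.** We use the following theorem on homotopical depth [HLê, Ey]. If $Z$ is a local complete intersection and $B$ is an analytic subset of codimension at least $r$, then the pair $(Z,Z\setminus B)$ is $(r-1)$-connected.

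Suppose $\iota\ge4$, and let $J$ be the universal cover of $\mathrm{Pic}^d(C)$. Then $Z_d$ is contractible, and for large $d$ the complement of $M_d$ has codimension at least $3$. So $M_d$ is simply connected. The space $\Gamma$ is also simply connected, because $\Sigma$ is $3$-connected.

By Proposition 7 and the relative Hurewicz theorem, $M_d\to\Gamma$ is an isomorphism on homotopy groups in the range. This property passes to the quotients by the deck group and by $\mathbb C^*$.

**Based maps.** Let $C=\mathbb P^1$, and let $\mathrm{ev}$ denote evaluation at $\infty$, with values in $\Sigma$. The fibre $M_{d,\sigma}$ is $\mathrm{Hol}_d^*(\mathbb P^1,X)$ with base point $[\sigma]$. The map $\mathrm{ev}:\Gamma\to\Sigma$ is a fibre bundle, and its fibre $\Gamma_\sigma$ maps to $\Omega_d^2X$ by a weak equivalence.

Consider $\mathcal F=Rj_*k_{M_d}$ on $Z_d^{\{\infty\}}$. It has depth $\ge\dim\Sigma+\iota d$ and is invariant under (2). By (3) it is locally a product over $\Sigma$ at good points. By (D4),
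$$R\,\mathrm{ev}_*k_{M_d}=\mathcal F|_{\Sigma t^d}.$$
The proof of Lemma 4(a) shows that the cohomology sheaves of this complex are locally constant in the range. Comparison on $Z_{d,\sigma}$ identifies their stalks, in the range, with $H^*(M_{d,\sigma};k)$.

So in the range, the cone of $R\,\mathrm{ev}_*k_\Gamma\to R\,\mathrm{ev}_*k_{M_d}$ has locally constant cohomology sheaves. It has no hypercohomology there, by Proposition 7. Since $\Sigma$ is simply connected, its lowest nonzero cohomology sheaf would have a nonzero global section. Hence these sheaves vanish in the range.

Thus $M_{d,\sigma}\to\Gamma_\sigma$ is a homology isomorphism in the range over every field, and therefore over $\mathbb Z$. If $\iota\ge4$, both spaces are simply connected for large $d$; for $M_{d,\sigma}$, apply the homotopical depth theorem to the contractible space $Z_{d,\sigma}$. The relative Hurewicz theorem completes the proof. ∎
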